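\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\WW}{\mathcal W}
\newcommand{\Id}{\mathrm I_d}
\newcommand{\MI}{\mathrm{MI}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\dTal}{\delta_{\mathrm{Tal}}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}

\title{Optimal transport to log-concave measures\\ via the F\"ollmer process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that driving the F\"ollmer processes of two measures by the same Brownian motion solves the quadratic optimal transport problem up to a factor of $11$, provided that one of the measures is log-concave. The other measure and the dimension are arbitrary. This gives a formula for the Wasserstein distance, up to universal constants, in terms of covariance processes. It also shows that all log-concave measures can be realized on one probability space in such a way that every pair is almost optimally coupled. In particular, they embed into Hilbert space with universal distortion. Both conclusions fail for general measures. We complement these results by determining the deficit in Talagrand's Gaussian transport-entropy inequality up to a factor of $2$, and by proving a dimension-free Sobolev bound for the Brownian transport map.
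\end{abstract}

\section{Introduction}
Let $\gamma$ be the standard Gaussian measure on $\RR^d$. Talagrand's transport-entropy inequality \cite{Tal} bounds the cost of moving a measure $\mu$ onto $\gamma$ by its relative entropy:
$$\WW_2^2(\mu,\gamma)\le 2\mathrm D(\mu||\gamma).$$
Here $\mathrm D(\mu||\gamma)=\int\ln\frac{d\mu}{d\gamma}\,d\mu$, and $\WW_2^2(\mu,\nu)$ is the infimum of $\EE|X-Y|^2$ over all couplings of $X\sim\mu$ and $Y\sim\nu$. Throughout, every measure is a probability measure with a finite second moment.

Lehec \cite{Leh} proved the inequality with an explicit coupling. Let $X\sim\mu$ and, conditionally on $X$, let $(X_t)_{t\in[0,1]}$ be a Brownian bridge from $0$ to $X$. This is the F\"ollmer process of $\mu$ \cite{Fol}. For some Brownian motion $B$, it solves
\begin{equation}\label{eq:follmer}
dX_t=v_t(X_t)\,dt+dB_t,\qquad v_t(x)=\frac{\EE[X|X_t=x]-x}{1-t},
\end{equation}
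and it represents $X$ as a stochastic integral,
$$X=\EE X+\int_0^1\Gamma^\mu_t\,dB_t,\qquad \Gamma_t^\mu=\frac{\Cov(X|X_t)}{1-t}.$$
Suppose that $\mu$ is centered and set $h(t)=\EE\norm{\Gamma^\mu_t-\Id}_{HS}^2$. Mikulincer \cite{Mik} based his stability estimates for Talagrand's inequality on the hierarchy
\begin{equation}\label{eq:hierarchy}
\mathrm I(\mu||\gamma)=\int_0^1\frac{h(t)}{(1-t)^2}dt,\qquad
2\mathrm D(\mu||\gamma)=\int_0^1\frac{h(t)}{1-t}dt,\qquad
\WW_2^2(\mu,\gamma)\le\int_0^1h(t)\,dt,
\end{equation}
where $\mathrm I(\mu||\gamma)$ is the relative Fisher information. The first two relations are identities. The third only records the cost of one coupling, and it is natural to ask how much this coupling loses.

The question makes sense for any two measures $\mu$ and $\nu$. If their F\"ollmer processes are driven by the same Brownian motion, then the endpoints $X^\mu$ and $X^\nu$ form a coupling, which we call the \emph{F\"ollmer coupling}. Couplings of this type give the central limit theorems of \cite{EMZ}. Under the name of parallel coupling, the same construction is the starting point of Klartag and Lehec's proof of the thin-shell conjecture \cite{KL}. Alberts, Xu and Ye \cite{AXY} studied $\norm{X^\mu-X^\nu}_{L^2}$ as a metric and proposed it as a computable substitute for $\WW_2$. They proved that the two metrics induce the same topology on measures supported in a fixed compact set. Our goal is to show that, in the presence of log-concavity, they are equivalent up to a universal constant.

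\subsection*{Results}
We call a measure log-concave if it has a log-concave density on some affine subspace. For such a measure $\nu$, equation \eqref{eq:follmer} has a unique strong solution. Hence $X^\nu$ is a function of $B$, known as the Brownian transport map \cite{MS}. To couple $\nu$ with an arbitrary $\mu$, we construct the F\"ollmer process of $\mu$ first and feed its Brownian motion into the equation of $\nu$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\nu$ be a log-concave measure on $\RR^d$ and let $\mu$ be any measure on $\RR^d$. Then their F\"ollmer coupling satisfies
$$\WW_2(\mu,\nu)\le\norm{X^\mu-X^\nu}_{L^2}\le 11\,\WW_2(\mu,\nu).$$
In particular, if both measures are centered,
$$\frac1{121}\int_0^1\EE\norm{\Gamma_t^\mu-\Gamma_t^\nu}_{HS}^2dt\ \le\ \WW_2^2(\mu,\nu)\ \le\ \int_0^1\EE\norm{\Gamma_t^\mu-\Gamma_t^\nu}_{HS}^2dt .$$
\end{theorem}

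No smoothness, strong convexity or normalization of the covariance is assumed, and $\mu$ may be discrete. We have not tried to optimize the constant. The theorem shows that the last relation in \eqref{eq:hierarchy} is an equivalence, and that it remains one when $\gamma$ is replaced by any log-concave measure. It also shows that an estimate on $\WW_2$ proved through the parallel coupling of log-concave measures loses at most a constant factor in the choice of coupling.

An optimal coupling depends on both of its marginals, whereas $X^\nu$ depends on $\nu$ alone. We can therefore couple all log-concave measures at once. Call a measure on $\ell_2$ log-concave if its finite-dimensional marginals are log-concave.

\begin{corollary}\label{cor:embed}
There is a probability space which carries, for every log-concave measure $\nu$ on $\ell_2$, a random vector $X^\nu\sim\nu$, such that for any two log-concave measures $\mu$ and $\nu$,
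$$\WW_2(\mu,\nu)\le\norm{X^\mu-X^\nu}_{L^2}\le 11\,\WW_2(\mu,\nu).$$
Thus the log-concave measures, with the metric $\WW_2$, embed into Hilbert space with distortion at most $11$.
\end{corollary}

Universal distortion is classical for measures on the line, through quantile functions, and for Gaussian measures, through the square root of the covariance (see \cite{LM} for a recent proof). To our knowledge it was not known for uniform measures on convex bodies. By the Johnson--Lindenstrauss lemma, the corollary places any $N\ge2$ log-concave measures in a Euclidean space of dimension $O(\ln N)$, with distortion $12$.

Corollary \ref{cor:embed} should be compared with linearized optimal transport, in which $\nu$ is represented by its Brenier map from a fixed source \cite{MDC,DM,LMe}. For general targets in a fixed ball, that representation is $\frac13$-H\"older and the exponent is sharp \cite{OAI,Ruan,WW}. It is Lipschitz at targets whose Brenier map is bi-Lipschitz, with a constant which depends on the condition number of the map \cite{MBNW}. For the Kim--Milman flow map, stability in Fisher information \cite{CPZ} and near-Lipschitz stability \cite{CEP} are known under regularity assumptions on a target. These results concern other maps and other classes of measures. Theorem \ref{thm:main} gives the exponent $1$, with an absolute constant, at every log-concave target.

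Some assumption on the measures is necessary. Andoni, Naor and Neiman \cite{ANN} showed that the space of all measures on $\RR^3$ does not embed into Hilbert space, even coarsely. Simultaneous near-optimal couplings already fail for mixtures of two point masses in the plane.

\begin{proposition}\label{prop:counter}
For every $N\ge2$ there are measures $\mu_1,\dots,\mu_N$ on $\RR^2$, each supported on two points, with the following property. Whenever $X_j\sim\mu_j$ are defined on one probability space, there are $i\neq j$ such that
$$\EE|X_i-X_j|^2\ge\frac N5\,\WW_2^2(\mu_i,\mu_j)>0.$$
\end{proposition}

Finally, we return to the deficit $\dTal(\mu)=2\mathrm D(\mu||\gamma)-\WW_2^2(\mu,\gamma)$. The results of \cite{Mik} rest on the bound $\dTal(\mu)\ge\int_0^1 t\frac{h(t)}{1-t}dt$, which follows from \eqref{eq:hierarchy}. A constant-factor estimate for $\WW_2$ says nothing about this difference. However, two classical differential inequalities show that the correct weight is of order $\sqrt t$.

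\begin{theorem}\label{thm:deficit}
Let $\mu$ be a centered measure on $\RR^d$ with $\mathrm D(\mu||\gamma)<\infty$. Then
$$\int_0^1\frac{\sqrt t}{1+\sqrt t}\,\frac{h(t)}{1-t}\,dt\ \le\ \dTal(\mu)\ \le\ 2\int_0^1\frac{\sqrt t}{1+\sqrt t}\,\frac{h(t)}{1-t}\,dt .$$
\end{theorem}

\subsection*{Organization}
Section \ref{sec:counter} contains the example behind Proposition \ref{prop:counter}. In Section \ref{sec:follmer} we outline the method and prove three properties of the F\"ollmer coupling. Section \ref{sec:proof} uses them to prove Theorem \ref{thm:main} and Corollary \ref{cor:embed}, and ends with the proof of Theorem \ref{thm:deficit}. In Section \ref{sec:app} we apply Theorem \ref{thm:main} to the regularity of the Brownian transport map.

\section{A counterexample without log-concavity}\label{sec:counter}
We use a rotating pair of points, a standard example in the stability theory of Brenier maps (see \cite{MDC}).

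\begin{proof}[Proof of Proposition \ref{prop:counter}]
For $0\le j\le N$, let $e_j=(\cos\frac{\pi j}N,\sin\frac{\pi j}N)$ and let $\mu_j$ be uniform on $\{\pm e_j\}$. Then $\mu_0=\mu_N$, and we set $X_0=X_N$. Write $X_j=\varepsilon_je_j$ with $\varepsilon_j\in\{\pm1\}$. Since $e_N=-e_0$, we have $\varepsilon_N=-\varepsilon_0$. Hence $\PP(\varepsilon_j\ne\varepsilon_{j+1})\ge1/N$ for some $j$. On this event $|X_j-X_{j+1}|^2=|e_j+e_{j+1}|^2\ge2$, so $\EE|X_j-X_{j+1}|^2\ge2/N$. On the other hand, $0<\WW_2^2(\mu_j,\mu_{j+1})\le\pi^2/N^2$.
\end{proof}

For compactly supported measures, \eqref{eq:follmer} also has a unique strong solution. The proposition therefore applies to the F\"ollmer coupling, and Theorem \ref{thm:main} is false for general $\nu$.

\section{The F\"ollmer process}\label{sec:follmer}
The F\"ollmer process reveals its endpoint one scale at a time. Comparing two such processes by Gr\"onwall's inequality adds up the errors made at the different scales. We need to add up their squares, and to charge the error at scale $\sqrt r$ to the decrease of $r\mapsto\WW_2^2(\mu*\gamma_r,\nu*\gamma_r)$ near that scale. Here $\gamma_r$ is the centered Gaussian measure with covariance $r\Id$.

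Log-concavity provides the squares, because it makes the control problem solved by the F\"ollmer drift convex. It then suffices to exhibit a good competitor for this problem. We build one from a noisy observation of the optimal displacement between $\mu$ and $\nu$.

The control problem goes back to \cite{Fol,Bor,Leh}. Shifting a process by an auxiliary drift is familiar from coupling proofs of Harnack inequalities (see \cite{AC}). Paying for a reduction of variance with mutual information is an idea from Eldan's measure decompositions \cite{Eld2}.

\subsection{The localization clock}
It is convenient to use the time scale of stochastic localization \cite{Eld}. Let $X\sim\mu$, let $W$ be an independent Brownian motion, and define the \emph{observation process}
$$\theta_s=sX+W_s,\qquad s\ge0,$$
with its natural filtration $\FF_s$. Put
$$\Lambda_s^\mu(x)=\ln\int e^{\langle x,y\rangle-s|y|^2/2}\,d\mu(y),\qquad a_s^\mu=\nabla\Lambda_s^\mu .$$
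We use the following standard facts from filtering theory (see \cite[Chapters 7 and 8]{LS} and \cite{KP}). First, $\EE[X|\FF_s]=a_s^\mu(\theta_s)$, and
\begin{equation}\label{eq:sde}
d\theta_s=a_s^\mu(\theta_s)\,ds+d\beta_s,\qquad\theta_0=0,
\end{equation}
where the innovation $\beta$ is an $\FF$-Brownian motion. Second, $a_s^\mu(\theta_s)=\EE X+\int_0^s\nabla^2\Lambda^\mu_u(\theta_u)\,d\beta_u$ is a martingale which converges to $X$ in $L^2$. We also need Duncan's formula \cite{Dun,GSV} for the mutual information, which holds for every $X\in L^2$:
\begin{equation}\label{eq:duncan}
\MI(X;\FF_S)=\frac12\int_0^S\EE\big|X-\EE[X|\FF_s]\big|^2ds .
\end{equation}

With $t=s/(1+s)$, the process $(1+s)X_t$ has the law of $\theta$, and \eqref{eq:follmer} becomes \eqref{eq:sde} with $d\beta_s=(1+s)\,dB_t$. This relation does not involve $\mu$. So sharing $B$ is the same as sharing $\beta$.

If $p_r$ is the density of $\mu*\gamma_r$, then completing the square gives
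\begin{equation}\label{eq:tweedie}
\Lambda_s^\mu(x)=\frac{|x|^2}{2s}+\ln p_{1/s}\Big(\frac xs\Big)+\frac d2\ln\frac{2\pi}s .
\end{equation}
From now on $\nu$ is log-concave. By Pr\'ekopa's theorem so is $\nu*\gamma_r$, and \eqref{eq:tweedie} yields
\begin{equation}\label{eq:hessian}
0\preceq\nabla^2\Lambda_s^\nu\preceq\frac1s\Id .
\end{equation}
Since $\nu$ has an exponential moment, $\Lambda^\nu_s(x)$ is also continuous, with a bounded Hessian in $x$, for $(s,x)$ near $(0,0)$. Hence equation \eqref{eq:sde} for $\nu$ has a unique strong solution, whose law is that of the observation process of $\nu$.

Let $\eta$ be the solution driven by the innovation $\beta$ of $\theta$, and define
$$m_s=a_s^\mu(\theta_s)-a_s^\nu(\eta_s).$$
This is a continuous $\FF$-martingale, bounded in $L^2$. Its initial value $m_0$ is the difference of the barycenters, and $m_\infty=X^\mu-X^\nu$. The law of $(\theta,\eta)$ is determined by $\mu$ and $\nu$.

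\subsection{Properties of the F\"ollmer coupling}
For a process $f$, write $\bar f_s=\frac1s\int_0^sf_u\,du$ and
$$\norm f_S^2=\EE\int_0^S|f_s|^2ds,\qquad [f]_S^2=\EE\int_0^S|f_s-\bar f_S|^2ds .$$
Then $[\,\cdot\,]_S$ is a seminorm, and $[f]_S\le\norm{f-Z}_S$ for every random vector $Z$. Moreover,
\begin{equation}\label{eq:bracket}
[f]_S^2=\norm f_S^2-S\,\EE|\bar f_S|^2=\EE\int_0^S|f_s-\bar f_s|^2ds,
\end{equation}
where the last equality follows by differentiating $\int_0^S|f_s|^2ds-S|\bar f_S|^2$ in $S$. The first lemma expresses the cost of the coupling through these seminorms.

\begin{lemma}\label{lem:cost}
It holds that $\displaystyle\int_0^\infty[m]_S^2\,\frac{dS}{S^2}=\frac12\big(\EE|X^\mu-X^\nu|^2-|m_0|^2\big)$.
\end{lemma}
\begin{proof}
Let $q(s)=\EE|m_s|^2$. Martingale increments are orthogonal, so
$$[m]_S^2=\frac1S\iint_{0<s<s'<S}\EE|m_{s'}-m_s|^2\,ds\,ds'=\int_0^S\frac{u(S-u)}S\,dq(u).$$
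It remains to note that $\int_u^\infty u(S-u)S^{-3}dS=\frac12$ for every $u>0$.
\end{proof}

The second lemma says that smoothing both measures amounts to stopping the coupling early.

\begin{lemma}\label{lem:heat}
Let $r>0$ and let $m^r$ be the martingale associated with the pair $(\mu*\gamma_r,\nu*\gamma_r)$. Then $[m^r]_\sigma=[m]_{\sigma/(1+r\sigma)}$ for all $\sigma>0$.
\end{lemma}
\begin{proof}
Let $s=\sigma/(1+r\sigma)$, so that $\frac1s=r+\frac1\sigma$ and $ds=(s/\sigma)^2d\sigma$. Define
$$\tilde\theta_\sigma=\frac\sigma s\theta_s,\qquad\tilde\eta_\sigma=\frac\sigma s\eta_s,\qquad d\tilde\beta_\sigma=\frac\sigma s\,d\beta_s .$$
Then $\tilde\beta$ is a Brownian motion. The process $\tilde\theta_\sigma-\sigma X$ is centered, Gaussian and independent of $X$, with covariance $(\min(\sigma,\sigma')+r\sigma\sigma')\Id$. So $\tilde\theta$ has the law of the observation process of $\mu*\gamma_r$. Differentiating \eqref{eq:tweedie} gives
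\begin{equation}\label{eq:shift}
a_\sigma^{\mu*\gamma_r}(\tilde\theta_\sigma)-\frac{\theta_s}s=\frac s\sigma\Big(a_s^\mu(\theta_s)-\frac{\theta_s}s\Big).
\end{equation}
Since $rs=1-s/\sigma$, it follows that
$$d\tilde\theta_\sigma=\Big(r\theta_s+\frac s\sigma a_s^\mu(\theta_s)\Big)d\sigma+d\tilde\beta_\sigma=a_\sigma^{\mu*\gamma_r}(\tilde\theta_\sigma)\,d\sigma+d\tilde\beta_\sigma .$$
The same two identities hold for $\nu$ and $\tilde\eta$. Thus $(\tilde\theta,\tilde\eta)$ is the coupled pair of processes for the smoothed measures.

Now $\bar m_s=(\theta_s-\eta_s)/s=\overline{m^r}_\sigma$. Subtracting the two versions of \eqref{eq:shift} gives $m^r_\sigma-\overline{m^r}_\sigma=\frac s\sigma(m_s-\bar m_s)$. The claim follows from the last expression in \eqref{eq:bracket} by a change of variables.
\end{proof}

The third lemma contains the essential use of log-concavity. It says that a drift which nearly satisfies the equation of $\nu$ along its own path is close, in the seminorm, to the drift of the true solution.

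\begin{lemma}\label{lem:convex}
Let $\hat\beta$ be a Brownian motion in a filtration $\GG$. Let $\zeta$ solve $d\zeta_s=a_s^\nu(\zeta_s)\,ds+d\hat\beta_s$ with $\zeta_0=0$, and put $\alpha_s=a^\nu_s(\zeta_s)$. Let $b$ be $\GG$-progressively measurable with $\norm b_S<\infty$, and put $\zeta^b_s=\int_0^sb_u\,du+\hat\beta_s$. Then
$$[b-\alpha]_S^2\ \le\ \norm{b-a^\nu(\zeta^b)}_S^2\ =\ \norm b_S^2-2\,\EE\Lambda_S^\nu(\zeta_S^b).$$
\end{lemma}
\begin{proof}
Let $n=b-\alpha$, so that $\zeta_s^b-\zeta_s=s\bar n_s$. By \eqref{eq:hessian}, $|a_s^\nu(\zeta_s^b)-\alpha_s|\le|\bar n_s|$. Hardy's inequality then shows that $\norm{a^\nu(\zeta^b)}_S<\infty$.

We have $\partial_s\Lambda^\nu+\frac12\Delta\Lambda^\nu+\frac12|\nabla\Lambda^\nu|^2=0$. Apply It\^o's formula on $[\varepsilon,S]$ and let $\varepsilon\to0$, using the continuity of $\Lambda^\nu$ at the origin. This gives
$$\Lambda_S^\nu(\zeta^b_S)=\int_0^S\Big(\langle a_s^\nu(\zeta_s^b),b_s\rangle-\frac12|a_s^\nu(\zeta_s^b)|^2\Big)ds+\int_0^S\langle a_s^\nu(\zeta^b_s),d\hat\beta_s\rangle .$$
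Taking expectations proves the equality in the lemma. For $b=\alpha$, it reads $2\,\EE\Lambda^\nu_S(\zeta_S)=\norm\alpha_S^2$.

For the inequality, \eqref{eq:hessian} gives
$$\Lambda_S^\nu(\zeta_S^b)\le\Lambda_S^\nu(\zeta_S)+\int_0^S\langle\alpha_S,n_s\rangle\,ds+\frac S2|\bar n_S|^2 .$$
Since $\alpha$ is a $\GG$-martingale, $\EE\langle\alpha_S,n_s\rangle=\EE\langle\alpha_s,n_s\rangle$. Therefore
$$\norm b_S^2-2\,\EE\Lambda_S^\nu(\zeta_S^b)\ge\norm{\alpha+n}_S^2-\norm\alpha_S^2-2\,\EE\int_0^S\langle\alpha_s,n_s\rangle\,ds-S\,\EE|\bar n_S|^2=[n]_S^2 .\qedhere$$
\end{proof}

\section{Near-optimality of the F\"ollmer coupling}\label{sec:proof}
Define
$$w(r)=\WW_2^2(\mu*\gamma_r,\nu*\gamma_r),\qquad r\ge0 .$$
This function is continuous. It is non-increasing, since the same noise can be added to both sides of a coupling, and it is bounded below by $|m_0|^2$. We first bound $[m]_S$ by the decrease of $w$, and then sum over the scales.

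\subsection{Observing the displacement}
Let $(X,Y)$ be an optimal coupling of $\mu$ and $\nu$, and let $U=X-Y$. Take Brownian motions $W$ and $W'$, independent of each other and of $(X,Y)$, and set
$$\theta_s=sX+W_s,\qquad\xi_s=\frac s2U+W_s' .$$
As before, $\FF$ is the filtration of $\theta$, and $\beta,\eta,m$ are built from $\theta$ alone. Let $\GG$ be the larger filtration generated by $(\theta,\xi)$. This pair is the observation process of $Z=(X,U/2)\in\RR^{2d}$.

Write $\hat X_s,\hat Y_s,\hat U_s$ for the conditional expectations of $X,Y,U$ given $\GG_s$. The first component of the innovation of $(\theta,\xi)$,
$$\hat\beta_s=\theta_s-\int_0^s\hat X_u\,du,$$
is a $\GG$-Brownian motion. Fix $S>0$ and put
$$V=\int_0^S\EE|U-\hat U_s|^2ds .$$
Duncan's formula \eqref{eq:duncan}, applied to $Z$, says that
\begin{equation}\label{eq:MI}
2\,\MI(Z;\GG_S)=\int_0^S\EE|X-\hat X_s|^2ds+\frac V4 .
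\end{equation}

\begin{lemma}\label{lem:key}
It holds that $[m]_S^2\le7V$.
\end{lemma}
\begin{proof}
Let $\alpha$ be as in Lemma \ref{lem:convex}, for the filtration $\GG$ and the Brownian motion $\hat\beta$. Let $e_s=\hat X_s-a_s^\mu(\theta_s)$. Since $\hat X=\hat U+\hat Y$,
\begin{equation}\label{eq:split}
m=\hat U+\big(\hat Y-\alpha\big)-\big(a^\nu(\eta)+e-\alpha\big).
\end{equation}
We estimate the three terms in turn.

\emph{The first term.} We have $[\hat U]_S^2\le\|\hat U-U\|_S^2=V$.

\emph{The second term.} Apply Lemma \ref{lem:convex} with $b=\hat Y$. The corresponding process satisfies
$$\zeta^b_S=\theta_S-\int_0^S\hat U_s\,ds=SY+W_S+\int_0^S(U-\hat U_s)\,ds .$$
The vector $W_S$ is independent of $Y$, and $U-\hat U_s$ is orthogonal to $\hat Y_s$. So
$$\EE\langle\zeta^b_S,Y\rangle=S\,\EE|Y|^2+\int_0^S\EE\langle Y-\hat Y_s,U-\hat U_s\rangle\,ds .$$
Let $\pi$ be the law of $Z$, and regard $Y$ as a function of $Z$. By the Gibbs variational principle, for every $x\in\RR^d$ and every measure $\rho$ on $\RR^{2d}$,
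$$\Lambda_S^\nu(x)\ge\int\Big(\langle x,Y\rangle-\frac S2|Y|^2\Big)d\rho-\mathrm D(\rho||\pi).$$
Take $x=\zeta_S^b$, which is $\GG_S$-measurable, and let $\rho$ be the conditional law of $Z$ given $\GG_S$. Taking expectations,
$$2\,\EE\Lambda^\nu_S(\zeta_S^b)\ge S\,\EE|Y|^2+2\int_0^S\EE\langle Y-\hat Y_s,U-\hat U_s\rangle\,ds-2\,\MI(Z;\GG_S).$$
Insert this bound and \eqref{eq:MI} into Lemma \ref{lem:convex}. Using $\EE|Y|^2-\EE|\hat Y_s|^2=\EE|Y-\hat Y_s|^2$, we obtain
$$[\hat Y-\alpha]_S^2\le\int_0^S\EE\Big(|X-\hat X_s|^2-|Y-\hat Y_s|^2-2\langle Y-\hat Y_s,U-\hat U_s\rangle\Big)ds+\frac V4 .$$
Since $X=Y+U$, the integrand equals $\EE|U-\hat U_s|^2$. Thus $[\hat Y-\alpha]_S^2\le\frac54V$.

\emph{The third term.} The two innovations are related by $d\beta_s=e_s\,ds+d\hat\beta_s$. Hence
$$d\eta_s=\big(a_s^\nu(\eta_s)+e_s\big)ds+d\hat\beta_s .$$
For $b=a^\nu(\eta)+e$ we therefore have $\zeta^b=\eta$, and Lemma \ref{lem:convex} gives
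$$[a^\nu(\eta)+e-\alpha]_S^2\le\norm e_S^2 .$$
Because $\FF_s\subset\GG_s$, we have $\EE|e_s|^2=\EE|X-a^\mu_s(\theta_s)|^2-\EE|X-\hat X_s|^2$. By \eqref{eq:duncan} and \eqref{eq:MI},
$$\norm e_S^2=2\,\MI(X;\FF_S)-2\,\MI(Z;\GG_S)+\frac V4\le\frac V4,$$
where the last step is the data processing inequality.

The triangle inequality in \eqref{eq:split} now gives $[m]_S\le\big(1+\frac{\sqrt5}2+\frac12\big)\sqrt V\le\sqrt{7V}$.
\end{proof}

We have not yet used the optimality of $(X,Y)$. It enters through the next lemma. If the displacement cannot be recovered from the observations, then resampling it improves the coupling of the smoothed measures.

\begin{lemma}\label{lem:resample}
For every $s>0$, $\ \EE|U-\hat U_s|^2\le2\big(w(0)-w(2/s)\big)$.
\end{lemma}
\begin{proof}
The vector $G=(W_s-W_s')/s$ has law $\gamma_{2/s}$ and is independent of $(X,Y)$. The noisy midpoint
$$M=\frac{\theta_s-\xi_s}s=\frac{X+Y}2+G$$
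is $\GG_s$-measurable. Let $U'$ be a conditionally independent copy of $U$ given $M$. Then $M+U/2=X+G$ has law $\mu*\gamma_{2/s}$. Also $M-U'/2$ has the same law as $M-U/2=Y+G$, namely $\nu*\gamma_{2/s}$. Consequently,
$$w(2/s)\le\EE\Big|\frac{U+U'}2\Big|^2=\EE|U|^2-\frac12\EE\big|U-\EE[U|M]\big|^2\le w(0)-\frac12\EE|U-\hat U_s|^2 .\qedhere$$
\end{proof}

Together, the two lemmas show that for every $\mu$, every log-concave $\nu$ and every $S>0$,
\begin{equation}\label{eq:onescale}
[m]_S^2\le14\int_0^S\big(w(0)-w(2/s)\big)\,ds .
\end{equation}

\subsection{Summing over the scales}
The bound \eqref{eq:onescale} cannot be inserted directly into Lemma \ref{lem:cost}, since a decrease of $w$ at a fine scale would be charged again at every coarser scale. We avoid this by smoothing the measures first, so that each scale uses its own optimal coupling.

\begin{proof}[Proof of Theorem \ref{thm:main}]
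The lower bound holds for any coupling. For the upper bound, fix $r>0$. Apply \eqref{eq:onescale} with $S=2/r$ to the measure $\mu*\gamma_r$ and the log-concave measure $\nu*\gamma_r$. By Lemma \ref{lem:heat},
$$[m]^2_{2/(3r)}=[m^r]^2_{2/r}\le14\int_0^{2/r}\big(w(r)-w(r+2/s)\big)\,ds=28\int_r^\infty\frac{w(r)-w(r+\tau)}{\tau^2}\,d\tau .$$
We integrate over $r\in(0,\infty)$. By Lemma \ref{lem:cost}, the left-hand side gives
$$\int_0^\infty[m]^2_{2/(3r)}\,dr=\frac23\int_0^\infty[m]_S^2\,\frac{dS}{S^2}=\frac13\big(\EE|X^\mu-X^\nu|^2-|m_0|^2\big).$$
For the right-hand side, let $\kappa=-dw$. This is a positive measure on $(0,\infty)$ whose mass is at most $w(0)-|m_0|^2$. By Tonelli's theorem,
$$\int_0^\infty\!\!\int_r^\infty\frac{\kappa\big((r,r+\tau]\big)}{\tau^2}\,d\tau\,dr=\int_0^\infty\!\!\int_0^p\frac{dr}{\max(r,p-r)}\,d\kappa(p)=2\ln2\cdot\kappa\big((0,\infty)\big).$$
Hence
$$\EE|X^\mu-X^\nu|^2-|m_0|^2\le168\ln2\,\big(\WW_2^2(\mu,\nu)-|m_0|^2\big).$$
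Since $1<168\ln2<121$, the first assertion follows. The second follows from it by It\^o's isometry.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:embed}]
Take a sequence of independent real Brownian motions. For a log-concave measure $\nu$ on $\RR^d\subset\ell_2$, define $X^\nu$ using the first $d$ of them. The drift $a_s^\nu$ takes values in $\RR^d$ and depends only on the first $d$ coordinates. So $X^\nu$ does not change if $\nu$ is regarded as a measure on $\RR^{d+1}$, and Theorem \ref{thm:main} applies to every pair of such measures.

For a log-concave measure $\nu$ on $\ell_2$, let $\nu_d$ be its projection onto $\RR^d$. Then $\WW_2(\nu_d,\nu)\to0$, so $X^{\nu_d}$ is a Cauchy sequence in $L^2$. Define $X^\nu$ to be its limit. It has law $\nu$, and the inequalities pass to the limit.
\end{proof}

\subsection{The deficit in Talagrand's inequality}
\begin{proof}[Proof of Theorem \ref{thm:deficit}]
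Let $g(t)=\EE|v_t(X_t)|^2$. By \cite{Leh,Mik}, $g(0)=0$ and $g'(t)=h(t)/(1-t)^2$. For $t=e^{-2r}$, the law $\mu_r$ of $X_t/\sqrt t$ is the Ornstein--Uhlenbeck evolution of $\mu$ at time $r$, and
$$2\mathrm D(\mu_r||\gamma)=\int_0^tg(u)\,du,\qquad\mathrm I(\mu_r||\gamma)=t\,g(t).$$
The function $\phi(r)=\WW_2^2(\mu_r,\gamma)$ is continuous on $[0,\infty)$, locally absolutely continuous on $(0,\infty)$, and at most $e^{-2r}\phi(0)$. For almost every $r$,
$$\phi+2\mathrm D(\mu_r||\gamma)\ \le\ -\phi'\ \le\ 2\sqrt{\phi\,\mathrm I(\mu_r||\gamma)}\ \le\ \phi+\mathrm I(\mu_r||\gamma).$$
The first bound is the evolution variational inequality \cite[Chapter 11]{AGS}, and the second is the speed estimate of Otto and Villani \cite{OV}. Multiplying by $e^r$ and integrating, we get
$$2\int_0^\infty e^r\mathrm D(\mu_r||\gamma)\,dr\le\WW_2^2(\mu,\gamma)\le\int_0^\infty e^r\mathrm I(\mu_r||\gamma)\,dr .$$
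By Tonelli's theorem, this is the same as
$$\int_0^1(1-\sqrt t)^2g'(t)\,dt\le\WW_2^2(\mu,\gamma)\le\int_0^1(1-\sqrt t)\,g'(t)\,dt .$$
Subtract these bounds from $2\mathrm D(\mu||\gamma)=\int_0^1(1-t)g'(t)\,dt$. It follows that $\dTal(\mu)$ lies between $\int_0^1(\sqrt t-t)g'(t)\,dt$ and twice this integral, which is the claim.
\end{proof}

\section{An application to the Brownian transport map}\label{sec:app}
Theorem \ref{thm:main} concerns changes in the measure. We now use it to control changes in the Brownian motion.

\begin{corollary}\label{cor:chaos}
Let $\nu$ be a log-concave measure on $\RR^d$ and let $X^\nu=\sum_{k\ge0}F_k$ be its Wiener chaos decomposition. Then
$$\sum_{k\ge1}k\,\EE|F_k|^2\le144\,\Tr\,\Cov(\nu).$$
\end{corollary}

The left-hand side is the expected squared Hilbert--Schmidt norm of the Malliavin derivative of $X^\nu$. It is always at least $\Tr\,\Cov(\nu)$, so the bound is sharp up to the constant. For isotropic measures, Mikulincer and Shenfeld \cite{MS} bounded the moments of the operator norm of this derivative by powers of $\ln d$. Hilbert--Schmidt bounds of order $d$ for a closely related derivative are at the heart of \cite{KL}. The argument below needs neither isotropy nor estimates on the eigenvalues of the covariance process.

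\begin{proof}[Proof of Corollary \ref{cor:chaos}]
Write $X^\nu=F(B)$. By uniqueness in \eqref{eq:follmer}, the construction commutes with translations, orthogonal maps and products. We may thus assume that $\nu$ is centered. Fix $\rho\in(0,1)$, and let $R$ be the orthogonal map of $\RR^{2d}$ given by
$$R(x,y)=\big(\rho x+\sqrt{1-\rho^2}\,y,\ -\sqrt{1-\rho^2}\,x+\rho y\big).$$
Let $\mathbf B=(B,B')$ be a Brownian motion in $\RR^{2d}$. The Brownian transport map of $\nu\otimes\nu$ is $\mathbf F(\mathbf B)=(F(B),F(B'))$. That of its image under $R$ is $R\,\mathbf F(R^{-1}\mathbf B)$. The Wasserstein distance between these two measures is at most
$$\varepsilon:=\norm{R\,\mathbf F(\mathbf B)-\mathbf F(\mathbf B)}_{L^2}=\sqrt{4(1-\rho)\,\Tr\,\Cov(\nu)} .$$
By Theorem \ref{thm:main} and the triangle inequality,
$$\norm{\mathbf F(R^{-1}\mathbf B)-\mathbf F(\mathbf B)}_{L^2}=\norm{R\,\mathbf F(R^{-1}\mathbf B)-R\,\mathbf F(\mathbf B)}_{L^2}\le11\varepsilon+\varepsilon .$$
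Each component of $R^{-1}\mathbf B$ has correlation $\rho$ with the corresponding component of $\mathbf B$. By Mehler's formula, the square of the left-hand side equals $4\sum_k(1-\rho^k)\,\EE|F_k|^2$. Divide by $4(1-\rho)$ and let $\rho\uparrow1$. Monotone convergence completes the proof.
\end{proof}

\end{document}
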